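\documentclass[11pt, reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{remarks}{\sc Remarks}

\newcommand{\T}{\mathbb T^d}
\newcommand{\E}{\mathcal E}
\newcommand{\pair}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\avg}{\operatorname*{avg}}

\begin{document}

\title[Mean-field limit with general critical interactions]
{The mean-field limit for Brownian particles with \\ general critical interactions, and its application \\ to the Keller--Segel system up to blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the mean-field limit for Brownian particles on the torus whose pair interaction has singularities of scaling-critical order and arbitrary strength. The kernel ranges over a Morrey subclass of the weakly form-bounded vector fields. No smoothness, sign, symmetry, divergence or gradient condition is imposed. Convergence holds as long as the solution of the limit equation stays bounded. For kernels bounded by $A|x|^{-1}$ it holds for every weak solution of the particle system, with a Wasserstein rate that is optimal up to an arbitrarily small power of $N$. In particular, the two-dimensional Keller--Segel particle system without cut-off converges for every value of the sensitivity, supercritical ones included, up to the blow-up time, and its fluctuations are Gaussian.
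\end{abstract}

\maketitle

\subsection{}
Let $d\geqslant 2$ and $\T=\mathbb R^d/\mathbb Z^d$. Functions on $\T$ are identified with periodic functions on $\mathbb R^d$, and $|x|$ is the distance to $0$ in $\T$. We write $\|\cdot\|_p$ for the norm of $L^p(\T)$, $p'=p/(p-1)$, $\langle f,\mu\rangle=\int f\,d\mu$, and $\avg_Bf$ for the mean of $f$ over a ball $B$. The heat semigroup is $P_a=e^{a\Delta}$, with kernel $\gamma_a$. The Wasserstein distance of order one is $\mathcal W_1$, and $\mathcal M$ is the centred Hardy--Littlewood maximal operator.

Let $K:\T\to\mathbb R^d$ be Borel and integrable, and let $\rho_0$ be a bounded probability density. We study the particle system
\begin{equation}\label{sde}
dX^i_t=b^i_t\,dt+\sqrt2\,dW^i_t,\qquad b^i_t:=\frac1N\sum_{j\neq i}K(X^i_t-X^j_t),\qquad 1\leqslant i\leqslant N,
\end{equation}
where the $X^i_0$ are independent with density $\rho_0$. Its empirical measure $\mu_t:=\frac1N\sum_i\delta_{X^i_t}$ is to be compared with the solution of
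\begin{equation}\label{pde}
\partial_t\rho=\Delta\rho-{\rm div}\,(\rho\,K\ast\rho),\qquad \rho|_{t=0}=\rho_0.
\end{equation}
By the contraction principle, \eqref{pde} has a unique locally bounded mild solution on a maximal interval $[0,T_*)$. If $T_*<\infty$, then $\|\rho_t\|_\infty\to\infty$ as $t\uparrow T_*$. We fix $T<T_*$.

A strong attraction can make \eqref{sde} collapse, so solutions have a lifetime. A \textit{solution} consists of a filtered probability space with independent Brownian motions $W^i$, a stopping time $\zeta\leqslant T$, and a continuous adapted process $X$ that satisfies \eqref{sde} on $[0,\zeta]$, with $\int_0^\zeta|b^i_t|dt<\infty$ a.s.

\subsection{}
We use the following classes of kernels.

\smallskip

(1) The class $\mathbf F^{1/2}_\delta$ of weakly form-bounded vector fields of \cite{K1} is defined by the inequality $|K|\leqslant\delta(\lambda-\Delta)^{1/2}$ between quadratic forms, for some $\lambda>0$.

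\smallskip

(2) A function $k\geqslant0$ is in the scaling-invariant Morrey class $\mathbf M_q$, $q\geqslant 1$, if
$$
\sup_{x,\ 0<\varrho\leqslant1}\ \varrho\,\bigl(\avg_{B(x,\varrho)}k^q\bigr)^{1/q}<\infty.
$$

(3) For $k\in\mathbf M_q$ define the strength of the singularity at $z$ by
$$
\delta_k(z):=\lim_{R\downarrow0}\ \sup_{B(x,\varrho)\subset B(z,R)}\varrho\,\bigl(\avg_{B(x,\varrho)}k^q\bigr)^{1/q}.
$$
We write $k\in\mathbf M_q^0$ if $\delta_k(z)=0$ for Lebesgue almost every $z$. There is no bound on the size of $\delta_k$ on the exceptional set.

\smallskip

For every $q>1$,
$$
|K|\in\mathbf M_q\ \Longrightarrow\ K\in\mathbf F_\delta^{1/2}\text{ for some }\delta\ \Longrightarrow\ |K|\in\mathbf M_1,
$$
see \cite{A,K3}. The class $\mathbf M_q^0$ contains every $k\in\mathbf M_q$ that is locally bounded outside a closed null set. For $q$ close to $1$ it contains $L^d$ and the functions
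$$
\frac A{|x|},\qquad \sum_n\frac{A_n}{|x-z_n|}\quad\Bigl(\sum_nA_n<\infty\Bigr),\qquad \bigl||x|-\tfrac14\bigr|^{-\beta}\quad(\beta<1).
$$

Given $k\in\mathbf M_q^0$, fix $1<p<\min\{q,2\}$ and put
$$
\omega:=\bigl(\mathcal M[1+k^q+k(-\,\cdot)^q]\bigr)^{p/q}.
$$
This function is even and lower semicontinuous, $\omega\geqslant1$, and $k^p\leqslant\omega$ a.e. A solution has \textit{finite energy} if $\int_0^\zeta\omega(X^i_t-X^j_t)dt<\infty$ a.s.\ for all $i\neq j$.

Our results are as follows.

\begin{theorem}[General kernels]\label{thm1}
Let $|K|\leqslant k\in\mathbf M_q^0$, $q>1$, and $T<T_*$. There are constants $r_0,c,C>0$, depending only on $d,p,q,k,T$ and $\sup_{t\leqslant T}\|\rho_t\|_\infty$, such that the following holds for all $N\geqslant2$.

\smallskip

{\rm(\textit{i})} The system \eqref{sde} has a solution of finite energy with $\mathbb P(\zeta<T)\leqslant Ce^{-cN}$.

\smallskip

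{\rm(\textit{ii})} Let $0<r\leqslant r_0$. For every solution of finite energy, outside an event of probability at most $CN^Ce^{-cNr^{d+2}}$, we have for all $t\leqslant\zeta$
\begin{align}
\mathcal W_1(\mu_t,\rho_t)&\leqslant Cr^{p-1}\log\tfrac1r,\label{w1}\\
\|P_a(\mu_t-\rho_t)\|_\infty&\leqslant(r^2/a)^{d/4}+Cr^{p-1}\log\tfrac1r,\qquad r^2\leqslant a\leqslant1.\label{local}
\end{align}

{\rm(\textit{iii})} Assertion {\rm(\textit{ii})} remains true if $K$ is replaced in \eqref{sde}, but not in \eqref{pde}, by any $\tilde K$ with $|\tilde K|\leqslant k$ and $\|\tilde K-K\|_1\leqslant r^{p-1}$.
\end{theorem}

\begin{theorem}[Kernels of Hardy type]\label{thm2}
Let $|K(x)|\leqslant A|x|^{-1}$ with any $A<\infty$. Let $T<T_*$ and $0<\eta<1$. Then for {\rm every} solution of \eqref{sde}, outside an event of probability at most $C\exp(-cN^\eta)$, we have for all $t\leqslant\zeta$
\begin{align*}
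\mathcal W_1(\mu_t,\rho_t)&\leqslant CN^{-\frac1d+\eta},\\
\|P_{\varrho^2}(\mu_t-\rho_t)\|_\infty&\leqslant\Bigl(\frac{N^\eta}{N\varrho^d}\Bigr)^{1/2}+CN^{-\frac1d+\eta},\qquad N^{-\frac{1-\eta}d}\leqslant\varrho\leqslant1.
\end{align*}
\end{theorem}

\begin{theorem}[Fluctuations]\label{thm3}
Let $d=2$. Let $K$ be odd and $C^2$ outside the origin, with $|\nabla^jK(x)|\leqslant A|x|^{-1-j}$ for $j=0,1,2$. Let $\rho_0$ and $\varphi$ be smooth, and $T<T_*$. Take any sequence of solutions of \eqref{sde} with $\mathbb P(\zeta=T)\to1$. Then $\sqrt N\langle\varphi,\mu_\zeta-\rho_\zeta\rangle$ converges in law to a centred Gaussian variable with variance
$$
\langle\varphi_0^2,\rho_0\rangle-\langle\varphi_0,\rho_0\rangle^2+2\int_0^T\langle|\nabla\varphi_s|^2,\rho_s\rangle\,ds.
$$
Here $\varphi_s$ solves $\partial_s\varphi_s+\Delta\varphi_s+(K\ast\rho_s)\cdot\nabla\varphi_s-K\ast(\rho_s\nabla\varphi_s)=0$, $\varphi_T=\varphi$, where the last convolution includes the scalar product.
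\end{theorem}

\begin{remarks}
1.~The Keller--Segel system is the case $d=2$, $K=\chi\nabla\Gamma$, $-\Delta\Gamma=\delta_0-1$. Its critical sensitivity is $\chi=8\pi$. All three theorems apply for every $\chi$.

2.~The choice $r=N^{-1/(d+3)}$ in Theorem \ref{thm1} gives an algebraic rate. A fixed $r$ gives exponential concentration.

3.~The exponent $1/d$ in Theorem \ref{thm2} cannot be improved: a measure with $N$ atoms is at $\mathcal W_1$-distance at least $cN^{-1/d}$ from a given bounded density.
\end{remarks}

\subsection{Earlier results.}
Kinzebulatov \cite{K1} constructed a Feller process for drifts in $\mathbf F_\delta^{1/2}$ with $\delta$ below a constant depending on the dimension, and the corresponding SDE was solved in \cite{KS}. This class allows singularities of different kinds, such as those listed above, to be combined. The smallness condition deteriorates with the dimension, which obstructs its use for particle systems. For the smaller class of form-bounded kernels, the system \eqref{sde} with fixed $N$ was studied in \cite{K2}, below a critical strength. That class does not contain $|x|^{-1}$ when $d=2$.

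The known mean-field limits for singular kernels fall into three groups.

(a) \textit{Subcritical kernels}, for instance $K\in L^m$ with $m>d$, need no structure \cite{HRZ}. See \cite{BDJ} for a duality method for square integrable kernels.

(b) \textit{Critical and more singular kernels with structure.} These include the vortex model \cite{FHM}, kernels with $K$ and ${\rm div}\,K$ in $W^{-1,\infty}$ \cite{JW}, repulsive Riesz kernels \cite{S}, and attractive logarithmic potentials below the critical strength \cite{BJW,CRS}. Gaussian fluctuations for the vortex model were proved in \cite{WZZ}. For systems without noise, and kernels regular outside the origin, see \cite{H,NS}.

(c) \textit{The Keller--Segel system.} Convergence along subsequences was proved by Fournier and Jourdain for $\chi<2\pi$ \cite{FJ}, and by Tardy for $\chi\leqslant8\pi$ \cite{T}. Bresch, Jabin and Wang \cite{BJW} obtained a rate on the torus for $\chi<8\pi$. For $\chi>8\pi$ the particle system explodes in finite time \cite{FT}. In that range convergence up to $T_*$ is known when the kernel is smoothed at a scale much larger than the distance between particles \cite{ORT}.

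To the best of our knowledge, the limit was not known for the unregularized Keller--Segel system with $\chi>8\pi$, nor for critical kernels of large strength without structure.

\subsection{Comments}

1.~No threshold on the strength appears because a pair interacts with strength of order $1/N$. A collapse therefore needs a positive fraction of all the particles. This cannot happen while $\mu_t$ has a bounded density at some small scale $r$. Proposition \ref{energy} turns a density bound at the single scale $r$ into control of the interactions at all smaller scales, and Proposition \ref{replace} shows that these interactions do not affect the density bound.

2.~Several ingredients are known. It\^o's formula for $|X^i-X^j|^\alpha$ is the basic tool of \cite{FJ}. Solving a Poisson equation to estimate a time integral is the It\^o--Tanaka trick \cite{FGP}. The pointwise bound \eqref{A4} is Hedberg's inequality \cite{He}, used here as in the theory of $-\Delta u=|\nabla u|^{p'}+\omega$ \cite{HMV}. The majorant $\omega$ comes from \cite{CR}. Duhamel's formula for a mollified empirical measure is the standard method for moderate interactions \cite{FLO,ORT}. What we add is the local energy estimate, and the resulting reduction of the true singular system to a moderately interacting one.

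3.~We do not treat the endpoint $q=1$, so the whole of $\mathbf F^{1/2}_\delta$ is not covered. We make no claim about uniqueness for \eqref{sde}, or about times after $T_*$.

\section{Proof of Theorem \ref{thm1}}

We prove (\textit{ii}) and (\textit{iii}) together, so $b^i$ is built from $\tilde K$. Assertion (\textit{i}) is deduced at the end. We write $A\lesssim B$ if $A\leqslant CB$ with $C$ as in the theorem. Put
$$
\theta:=p-1\in(0,1),\qquad \Lambda:=2+\sup_{t\leqslant T}\|\rho_t\|_\infty,\qquad \tau:=\zeta\wedge\inf\{t:\|P_{r^2}\mu_t\|_\infty\geqslant\Lambda\}.
$$
The plan is to bound the local energy up to time $\tau$, to use this bound to replace $\tilde K$ by $P_{r^2}\tilde K$, and then to prove $\tau=\zeta$ by Gronwall's inequality. Finiteness of the energy is used only on $[0,\tau]$.

Call $h\geqslant0$ \textit{slowly varying} if $h(x)\leqslant e^{|x-y|/r}h(y)$ for all $x,y$. Then $h\lesssim P_{r^2}h$. Hence, for $t<\tau$,
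\begin{equation}\label{dens}
\langle h,\mu_t\rangle\lesssim\|h\|_1,\qquad \mu_t(B(z,2r))\lesssim r^d,\qquad \|P_a\mu_t\|_\infty\lesssim1\quad(a\geqslant r^2/4).
\end{equation}
The function
$$
g(z):=\sup_{y}\ \sup_{0<a\leqslant2r^2}e^{-|z-y|/r}a^{p/2}P_a\omega(y)
$$
is slowly varying. Put
$$
\varepsilon_r:=\|g\|_1^{1/p},\qquad Q:=Nr^{d+2}\varepsilon_r^{-2}.
$$
By \eqref{A3}, $g\lesssim1$, $\varepsilon_r\geqslant r$, and $\varepsilon_r\to0$ as $r\downarrow0$. In particular $Nr^{d+2}\lesssim Q\leqslant Nr^d$. An event is \textit{negligible} if its probability is at most $CN^Ce^{-cQ}$. We shall show that \eqref{w1} and \eqref{local} hold outside a negligible event. We may assume $Q\geqslant1$, so that $r\geqslant N^{-1/d}$.

For a function $F(x,y)$ put
$$
\pair F:=\frac1{N^2}\sum_{i\neq j}F(X^i,X^j),\qquad \Omega^i:=\frac1N\sum_{j\neq i}\omega(X^i-X^j)\geqslant\frac12.
$$
Inside $\pair{\,\cdot\,}$, kernels such as $\omega$, $g$, $\tilde K$ are evaluated at $x-y$, and test functions at $x$. The symbols $b(x),\Omega(x)$ stand for $b^i,\Omega^i$, and $b(y),\Omega(y)$ for $b^j,\Omega^j$. Similarly, $\langle h\Omega,\mu\rangle=\frac1N\sum_ih(X^i)\Omega^i$.

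An It\^o process with constant non-degenerate diffusion matrix and integrable drift spends zero time in any Lebesgue null set, by Krylov's estimate \cite[Ch.~2]{Kr}. So relations that hold a.e.\ in $\T$ hold along $X^i_t-X^j_t$ for a.e.\ $t$. By Jensen's inequality,
$$
|b^i|\leqslant(\Omega^i)^{1/p}.
$$

\begin{proposition}\label{ito}
Let $|h|\leqslant\omega$, $w:=\int_0^{r^2}P_ah\,da$, and let $f(t,x)$ be smooth. Then on $[0,\tau]$
\begin{align*}
d\pair{fw}={}&\pair{2f(P_{r^2}h-h)+2\nabla f\cdot\nabla w+w(\partial_t+\Delta)f}\,dt\\
&+\pair{(w\nabla f+f\nabla w)\cdot b(x)-f\nabla w\cdot b(y)}\,dt+dM.
\end{align*}
Here $M$ is a continuous local martingale with $d\langle M\rangle\leqslant4N^{-2}\sum_i(U_i^2+V_i^2)\,dt$, where
$$
U_i:=\frac1N\sum_{j\neq i}|w\nabla f+f\nabla w|(X^i,X^j),\qquad V_i:=\frac1N\sum_{j\neq i}|f\nabla w|(X^j,X^i).
$$
\end{proposition}

\begin{proof}
Apply It\^o's formula with the smooth function $w_\epsilon=\int_\epsilon^{r^2}P_ah\,da$ in place of $w$, and let $\epsilon\downarrow0$. By \eqref{A2}, $w_\epsilon\to w$ uniformly. Moreover $\Delta w_\epsilon=P_{r^2}h-P_\epsilon h$ and $\nabla w_\epsilon$ converge a.e., and by \eqref{A2}, \eqref{A4} they are dominated by $C\omega$ and $C\omega^{1/p'}$. Since $|b^i|\leqslant(\Omega^i)^{1/p}$, $2/p'\leqslant1$, and the energy is finite, dominated convergence applies to every term.
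\end{proof}

Cover $\T$ by balls $B(z,r)$ of bounded overlap, with $z$ in a finite set. Put $I_m=[mr^2,(m+1)r^2]\cap[0,\tau]$, $m=0,1,\dots$, and define the \textit{local energy}
$$
\E:=\max_{z,m}\ r^{-d-2}\int_{I_m}\langle\mathbf 1_{B(z,r)}\Omega,\mu_t\rangle\,dt.
$$
It is finite a.s. For every slowly varying $h$,
\begin{equation}\label{weighted}
\int_{I_m}\langle h\Omega,\mu_t\rangle\,dt\lesssim r^2\E\|h\|_1.
\end{equation}

\begin{proposition}\label{energy}
If $r_0$ is small enough, then $\E\lesssim1$ outside a negligible event.
\end{proposition}

\begin{proof}
Let $w=\int_0^{r^2}P_a\omega\,da\geqslant0$. Then $w\lesssim r^{2-p}$ and $\|w\|_1\lesssim r^2$. Condition on $X^i_0$ and use Chernoff's inequality. Since $Nr^p\geqslant Q$, we get, outside a negligible event,
\begin{equation}\label{init}
\max_i\frac1N\sum_{j\neq i}w(X^i_0-X^j_0)\lesssim r^2.
\end{equation}

Fix $z$ and $m$. Put $J=[(m-1)r^2,(m+1)r^2]\cap[0,\tau]$ and $\chi=\mathbf 1_{B(z,2r)}$. Choose $0\leqslant f\leqslant\chi$ with $f=1$ on $[mr^2,\infty)\times B(z,r)$, $f=0$ for $t\leqslant(m-1)r^2$, and
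$$
r|\nabla f|+r^2|\Delta f|+r^2|\partial_tf|\lesssim1.
$$
Integrate the identity of Proposition \ref{ito}, with $h=\omega$, over $J$. The value of $\pair{fw}$ at the right end of $J$ is non-negative. Its value at the left end is zero if $m\geqslant1$, and is $\lesssim r^{d+2}$ if $m=0$, by \eqref{init} and \eqref{dens}. With $D$ as in \eqref{A4} we have $|\nabla w|+w/r\lesssim D$. Therefore
\begin{align*}
2\int_J\pair{f\omega}\,dt\leqslant{}&Cr^{d+2}+C\int_J\pair{\chi(P_{r^2}\omega+r^{-1}D)}\,dt\\
&+C\int_J\pair{\chi D\,\Omega(x)^{1/p}}\,dt+C\int_J\pair{\chi D\,\Omega(y)^{1/p}}\,dt+M_J,
\end{align*}
where $M_J$ is the increment of $M$ over $J$. We estimate the last four terms, using $\int_J\langle\chi\Omega,\mu\rangle dt\lesssim r^{d+2}\E$. Let $\vartheta\in(0,1)$.

\smallskip

(\textbf{a}) By \eqref{dens}, $\|(P_{2r^2}\omega)\ast\mu\|_\infty\lesssim1$. So the second bound in \eqref{A4} gives
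$$
\int_J\pair{\chi(P_{r^2}\omega+r^{-1}D)}\,dt\lesssim r^{d+2}(\vartheta\E+C_\vartheta).
$$

(\textbf{b}) By the first bound in \eqref{A4}, H\"older's inequality and \eqref{dens},
\begin{equation}\label{own}
\frac1N\sum_{j\neq i}D(X^i-X^j)\lesssim(g\ast\mu)(X^i)^{1/p}(\Omega^i)^{1/p'}\lesssim\varepsilon_r(\Omega^i)^{1/p'}.
\end{equation}
Hence $\int_J\pair{\chi D\,\Omega(x)^{1/p}}dt\lesssim\varepsilon_rr^{d+2}\E$.

\smallskip

(\textbf{c}) For $x\in B(z,2r)$ we have $g(x-y)\lesssim g(z-y)$. By H\"older's inequality, \eqref{dens} and \eqref{weighted},
\begin{align*}
\int_J\pair{\chi D\,\Omega(y)^{1/p}}\,dt
&\lesssim\Bigl(\int_J\pair{\chi g\,\Omega(y)}\,dt\Bigr)^{1/p}\Bigl(\int_J\pair{\chi\omega}\,dt\Bigr)^{1/p'}\\
&\lesssim\Bigl(r^d\int_J\langle g(z-\cdot)\Omega,\mu\rangle\,dt\Bigr)^{1/p}(r^{d+2}\E)^{1/p'}\lesssim\varepsilon_rr^{d+2}\E.
\end{align*}

(\textbf{d}) By \eqref{own}, $U_i^2\lesssim\varepsilon_r^2\chi(X^i)\Omega^i$. By the Cauchy--Schwarz inequality and $D^2\lesssim\omega$,
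$$
\frac1N\sum_iV_i^2\lesssim\langle\chi,\mu\rangle\pair{\chi\omega}\lesssim r^d\langle\chi\Omega,\mu\rangle.
$$
Since $r^d\leqslant r^2\leqslant\varepsilon_r^2$, the quadratic variation over $J$ satisfies $\langle M\rangle_J\lesssim N^{-1}\varepsilon_r^2r^{d+2}\E$. The exponential supermartingale gives $\mathbb P(M_J>\lambda\langle M\rangle_J+u)\leqslant e^{-2\lambda u}$. Take $\lambda=\vartheta N\varepsilon_r^{-2}$ and $u=r^{d+2}$. Then
$$
M_J\lesssim r^{d+2}(\vartheta\E+1)
$$
outside an event of probability $e^{-2\vartheta Q}$.

\smallskip

There are at most $CN^C$ pairs $(z,m)$. Taking the maximum over them, we obtain $\E\leqslant C_\vartheta+C(\vartheta+\varepsilon_r)\E$. It remains to choose $\vartheta$, and then $r_0$, so that $C(\vartheta+\varepsilon_r)\leqslant\frac12$.
\end{proof}

Let $\mathcal G$ be the event on which the bound of Proposition \ref{energy} and \eqref{init} hold, and the $C^{1/4}[0,T]$-norm of every $W^i$ is at most $N$. Its complement is negligible. On $\mathcal G$,
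\begin{equation}\label{total}
\int_0^\tau\langle\Omega,\mu_t\rangle\,dt\lesssim1,\qquad \int_I\langle|b|,\mu_t\rangle\,dt\lesssim|I|^{1/p'}\quad\text{for intervals }I\subset[0,\tau].
\end{equation}
It follows that on $\mathcal G$ the quantities estimated in the next two propositions are H\"older continuous in $t\leqslant\tau$ and in their other parameters, with constants at most $CN^C$. By a union bound over a grid of polynomial size, it suffices to prove those propositions for fixed values of the parameters, on the event $\mathcal G\cap\{t\leqslant\tau\}$.

For $t\leqslant T$, $z\in\T$ and $s\leqslant t$, put
$$
\sigma:=(t-s+r^2)^{1/2},\qquad G_s(x):=\gamma_{\sigma^2}(z-x),\qquad e_s(x):=\sigma^{-d}e^{-|z-x|/\sigma}.
$$
The function $e_s$ is slowly varying, $\|e_s\|_1\lesssim1$, and $|\nabla^jG_s|\lesssim\sigma^{-j}e_s$ for $j\leqslant2$. On each $I_m$ we can bound $e_s$ by a constant times its value at the left end. So \eqref{weighted} gives, on $\mathcal G\cap\{t\leqslant\tau\}$,
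\begin{equation}\label{sums}
\int_0^t\sigma^{-\alpha}\langle(1+e_s)\Omega,\mu_s\rangle\,ds\lesssim
\begin{cases}
1,&\alpha=1,\\
\log\frac1r,&\alpha=2,\\
r^{-d},&\alpha=d+2.
\end{cases}
\end{equation}

\begin{proposition}\label{replace}
Outside a negligible event, for all $t\leqslant\tau$ and $z\in\T$, the quantity
$$
B(t,z):=\int_0^t\bigl\langle\nabla G_s\cdot(b-\tilde K\ast P_{r^2}\mu_s),\mu_s\bigr\rangle\,ds
$$
satisfies $|B(t,z)|\lesssim r^\theta\log\frac1r$.
\end{proposition}

\begin{proof}
By \eqref{A2}, $\|P_{r^2}\tilde K\|_\infty\lesssim1/r$. So the diagonal terms $i=j$ contribute $O(1/(Nr))=O(r)$, and
$$
B(t,z)=\int_0^t\pair{\nabla G_s\cdot(\tilde K-P_{r^2}\tilde K)}\,ds+O(r).
$$
Let $0\leqslant\psi\leqslant1$ be smooth, with $\psi=0$ on $[0,r^2]$, $\psi=1$ on $[2r^2,\infty)$ and $|\psi'|\lesssim r^{-2}$. Put $f=\psi(t-s)\nabla G_s$. Since $|\tilde K|+|P_{r^2}\tilde K|\lesssim\omega$, replacing $\nabla G_s$ by $f$ changes the integral by $O(r^{-1}r^2\E)=O(r)$.

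Apply Proposition \ref{ito} to each pair of components of $f$ and $h=\tilde K$, and sum. By \eqref{A5},
$$
|\nabla w|+|w|/r\lesssim r^\theta\omega^{1/p'}.
$$
Also $|f|+r|\nabla f|\lesssim\sigma^{-1}e_s$ and $|\nabla f|\lesssim\sigma^{-2}e_s$. The terms of the identity are bounded as follows.

\smallskip

(\textbf{a}) The boundary term vanishes at $s=t$. At $s=0$ it is $O(\sigma^{-1}r^2)=O(r)$, by \eqref{init} and \eqref{dens}.

\smallskip

(\textbf{b}) The term with $\nabla f\cdot\nabla w$ is at most $Cr^\theta\int_0^t\sigma^{-2}\langle e_s\Omega,\mu_s\rangle ds\lesssim r^\theta\log\frac1r$.

\smallskip

(\textbf{c}) Since $(\partial_s+\Delta)G_s=0$, the function $(\partial_s+\Delta)f$ vanishes for $t-s>2r^2$ and is $O(r^{-3}e_s)$. Its contribution is $O(r^{-3}r^{1+\theta}r^2\E)=O(r^\theta)$.

\smallskip

(\textbf{d}) By Young's inequality $\omega^{1/p'}\Omega^{1/p}\leqslant\omega+\Omega$ and by \eqref{dens}, the two drift terms are at most
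$$
Cr^\theta\int_0^t\sigma^{-1}\pair{e_s(\omega+\Omega(x)+\Omega(y))}\,ds\lesssim r^\theta\int_0^t\sigma^{-1}\langle(1+e_s)\Omega,\mu_s\rangle\,ds\lesssim r^\theta.
$$

(\textbf{e}) By Jensen's inequality and $\omega^{2/p'}\leqslant\omega$,
$$
\langle M\rangle_t\lesssim\frac{r^{2\theta}}N\int_0^t\sigma^{-2}\pair{e_s^2\omega}\,ds\lesssim\frac{r^{2\theta}}N\int_0^t\sigma^{-d-2}\langle e_s\Omega,\mu_s\rangle\,ds\lesssim\frac{r^{2\theta}}{Nr^d}.
$$
Recall that $\mathbb P(|M_t|>u,\ \langle M\rangle_t\leqslant v)\leqslant2e^{-u^2/2v}$. Hence $|M_t|\leqslant r^\theta$ outside a negligible event.
\end{proof}

Put $\bar b_t=K\ast\rho_t$ and $\nu_t=\mu_t-\rho_t$. Split $\nu_t=\nu^0_t+\nu^1_t$, where the distribution $\nu^1_t$ is defined by
$$
\langle H,\nu_t^1\rangle:=\int_0^t\Bigl(\langle\nabla P_{t-s}H\cdot b,\mu_s\rangle-\langle\nabla P_{t-s}H\cdot\bar b_s,\rho_s\rangle\Bigr)ds.
$$
By It\^o's formula and \eqref{pde},
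\begin{equation}\label{nu0}
\langle H,\nu^0_t\rangle=\langle P_tH,\mu_0-\rho_0\rangle+\frac{\sqrt2}N\sum_i\int_0^t\nabla P_{t-s}H(X^i_s)\cdot dW^i_s.
\end{equation}
We also use the norm
$$
[h]:=\|h\|_1+\sup_{y\neq0}|y|^{-\theta}\|h(\cdot+y)-h\|_1.
$$

\begin{proposition}\label{noise}
Outside a negligible event, for all $t\leqslant\tau$:

\smallskip

{\rm(\textit{i})} $\|P_a\nu^0_t\|_\infty\leqslant(r^2/a)^{d/4}$ for $r^2/2\leqslant a\leqslant1$;

\smallskip

{\rm(\textit{ii})} $\|\tilde K\ast P_{r^2}\nu^0_t\|_\infty\lesssim r^\theta$;

\smallskip

{\rm(\textit{iii})} $|\langle h,P_{r^2}\nu^0_t\rangle|\lesssim r^\theta[h]$ for all $h$.
\end{proposition}

\begin{proof}
Let $H=P_{r^2/4}h$ with a fixed $h\in L^2$. By Jensen's inequality and \eqref{dens}, the quadratic variation of the stochastic integral in \eqref{nu0}, stopped at $\tau$, is at most
$$
\frac2N\int_0^{t\wedge\tau}\langle|\nabla P_{t-s}h|^2,P_{r^2/4}\mu_s\rangle\,ds\lesssim\frac{\|h\|_2^2}N.
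$$
The first term in \eqref{nu0} is an average of $N$ independent centred variables. They have variance $\lesssim\|h\|_2^2$ and are bounded by $Cr^{-d/2}\|h\|_2$. By Bernstein's inequality and the exponential martingale inequality, for $0<\vartheta\leqslant1$,
$$
\mathbb P\bigl(|\langle H,\nu^0_t\rangle|>\vartheta r^{d/2}\|h\|_2,\ t\leqslant\tau\bigr)\leqslant4e^{-c\vartheta^2Nr^d}.
$$

For (\textit{i}), take $h=\gamma_{a-r^2/4}(z-\cdot)$, so that $\|h\|_2\lesssim a^{-d/4}$, and take $\vartheta$ small.

For (\textit{ii}), take for $h$ a component of $(P_{3r^2/4}\tilde K)(z-\cdot)$. Then $\|h\|_2^2\leqslant\|h\|_\infty^{2-p}\|h\|_p^p\lesssim r^{p-2}$, and so $r^{d/2}\|h\|_2\lesssim r^{p/2}\leqslant r^\theta$.

Assertion (\textit{iii}) follows from (\textit{i}). Indeed, $P_{r^2}=P_1-\int_{r^2}^1\Delta P_{a/2}P_{a/2}\,da$ and $\|\Delta P_{a/2}h\|_1\lesssim a^{\theta/2-1}[h]$. Since $d\geqslant2$ and $\theta<1$,
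$$
|\langle h,P_{r^2}\nu^0_t\rangle|\lesssim[h]\Bigl(r+\int_{r^2}^1a^{\theta/2-1}(r^2/a)^{1/2}\,da\Bigr)\lesssim r^\theta[h].\qedhere
$$
\end{proof}

\begin{proof}[Proof of {\rm(\textit{ii})} and {\rm(\textit{iii})} of Theorem \ref{thm1}]
We work on $\mathcal G$, outside the negligible events of Propositions \ref{replace} and \ref{noise}. Put $v^0=P_{r^2}\nu^0$ and $v^1=P_{r^2}\nu^1$. For $t\leqslant\tau$,
\begin{equation}\label{duhamel}
v^1_t(z)=B(t,z)+\int_0^t\bigl\langle\nabla G_s\cdot(\tilde K\ast P_{r^2}\mu_s-\bar b_s),\mu_s\bigr\rangle\,ds+\int_0^t\langle\nabla G_s\cdot\bar b_s,\nu_s\rangle\,ds.
\end{equation}
Since $\rho$ and $\bar b$ are bounded, the mild form of \eqref{pde} gives $\|\rho_s\|_{C^\theta}+\|\bar b_s\|_{C^\theta}\lesssim s^{-\theta/2}$. Now
$$
\tilde K\ast P_{r^2}\mu_s-\bar b_s=\tilde K\ast v^1_s+\tilde K\ast v^0_s+\tilde K\ast(P_{r^2}\rho_s-\rho_s)+(\tilde K-K)\ast\rho_s.
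$$
The supremum of this function is $\lesssim\|v^1_s\|_\infty+r^\theta s^{-\theta/2}$. So the first integrand in \eqref{duhamel} is $\lesssim\sigma^{-1}(\|v^1_s\|_\infty+r^\theta s^{-\theta/2})$.

For the second integrand put $h=\nabla G_s\cdot\bar b_s$ and $L=\sigma^{-1-\theta}+\sigma^{-1}s^{-\theta/2}$. Then
$$
|h(x)-h(y)|\lesssim L|x-y|^\theta\bigl(e_s(x)+e_s(y)\bigr).
$$
Hence $[h]\lesssim L$ and $|h-P_{r^2}h|\lesssim Lr^\theta e_s$. By \eqref{dens} and Proposition \ref{noise}(\textit{iii}),
$$
|\langle h,\nu_s\rangle|\leqslant|\langle h-P_{r^2}h,\nu_s\rangle|+|\langle h,v^0_s\rangle|+|\langle h,v^1_s\rangle|\lesssim Lr^\theta+\sigma^{-1}\|v^1_s\|_\infty.
$$
As $\int_0^tL\,ds\lesssim1$, we arrive at
$$
\|v^1_t\|_\infty\lesssim r^\theta\log\tfrac1r+\int_0^t(t-s)^{-1/2}\|v^1_s\|_\infty\,ds,\qquad t\leqslant\tau.
$$
The function $t\mapsto\|v^1_t\|_\infty$ is bounded on $[0,\tau]$. So the singular Gronwall inequality yields
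$$
\|v^1_t\|_\infty\lesssim r^\theta\log\tfrac1r,\qquad t\leqslant\tau.
$$

Together with Proposition \ref{noise}(\textit{i}), this proves \eqref{local} for $t\leqslant\tau$. In particular,
$$
\|P_{r^2}\mu_\tau\|_\infty\leqslant\|\rho_\tau\|_\infty+1+Cr^\theta\log\tfrac1r<\Lambda
$$
if $r_0$ is small. By continuity, $\tau=\zeta$. Finally, Proposition \ref{noise}(\textit{iii}) gives
\begin{equation}\label{test}
|\langle h,P_{r^2}\nu_t\rangle|\lesssim[h]\,r^\theta\log\tfrac1r,\qquad t\leqslant\zeta.
\end{equation}
If $h$ is $1$-Lipschitz and $h(0)=0$, then $[h]\lesssim1$ and $\|h-P_{r^2}h\|_\infty\lesssim r$. This proves \eqref{w1}.
\end{proof}

\begin{proof}[Proof of {\rm(\textit{i})} of Theorem \ref{thm1}]
Fix $N$ and take $r=r_0$. Let $K_n=K\mathbf 1_{\{|K|\leqslant n\}}$, with $n$ so large that $\|K_n-K\|_1\leqslant r_0^\theta$. By Girsanov's theorem, the system with kernel $K_n$ has a solution $X^n$ on $[0,T]$ whose law is absolutely continuous with respect to that of $N$ independent Brownian particles. It has finite energy, because $\omega\in L^1$ and $\rho_0\in L^\infty$.

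By \eqref{total} and $\tau=\zeta$, there is a constant $C_1$, independent of $n$ and $N$, such that
$$
\zeta_n:=T\wedge\inf\Bigl\{t:\int_0^t\langle\Omega,\mu_s\rangle\,ds\geqslant C_1\Bigr\}
\qquad\text{satisfies}\qquad\mathbb P(\zeta_n<T)\leqslant Ce^{-cN}.
$$
The drifts, stopped at $\zeta_n$, are bounded in $L^p[0,T]$ uniformly in $n$. So the triples $(X^n_{\cdot\wedge\zeta_n},W^n,\zeta_n)$, lifted to $\mathbb R^{dN}$, are tight. Let $(X,W,\zeta)$ be a limit point, realized as an almost sure limit.

Then $W$ is a Brownian motion for the right-continuous filtration generated by $(X_t,W_t,\zeta\wedge t)$, and $\mathbb P(\zeta<T)\leqslant Ce^{-cN}$. The process $A_t=X_t-X_0-\sqrt2W_{t\wedge\zeta}$ is absolutely continuous. The energy of $X$ is finite, by Fatou's lemma and the lower semicontinuity of $\omega$.

It remains to identify $A$. Apply It\^o's formula to $w=\int_0^{\epsilon^2}P_aK_n\,da$ along $Z^n=X^{n,i}-X^{n,j}$, as in Proposition \ref{ito}. By \eqref{A5} with $r=\epsilon$,
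$$
\mathbb E\Bigl|\int_0^{t\wedge\zeta_n}(K_n-P_{\epsilon^2}K_n)(Z^n_s)\,ds\Bigr|\leqslant C_N\epsilon^\theta,
$$
uniformly in $n$. Since $P_{\epsilon^2}K_n\to P_{\epsilon^2}K$ uniformly, it follows that
$$
\mathbb E\Bigl|A^i_t-\frac1N\sum_{j\neq i}\int_0^{t\wedge\zeta}(P_{\epsilon^2}K)(X^i_s-X^j_s)\,ds\Bigr|\leqslant C_N\epsilon^\theta.
$$
Let $\epsilon\downarrow0$. We have $P_{\epsilon^2}K\to K$ a.e.\ and $|P_{\epsilon^2}K|\lesssim\omega$. So $(X,W,\zeta)$ solves \eqref{sde}.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

Take $k=A|x|^{-1}$ and $1<p<q<2$. Then $\omega\lesssim|x|^{-p}$, and $\varepsilon_r\lesssim r$ by \eqref{A3}. Hence $Q\gtrsim Nr^d$. We first remove the assumption of finite energy.

\begin{proposition}\label{uncond}
If $r_0$ is small enough, every solution satisfies $\int_0^\tau\pair{|x-y|^{-p}}\,dt<\infty$ a.s.
\end{proposition}

\begin{proof}
Let $\beta$ be smooth and non-increasing, with $\beta=1$ on $[0,r/2]$ and $\beta=0$ on $[r,\infty)$. For $0<\epsilon<r/2$ put
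$$
m(\varrho)=\beta(\varrho)\max\{\varrho,\epsilon\}^{1-p},\qquad\phi(z)=\int_0^{|z|}m(\varrho)\,d\varrho.
$$
The function $m$ is non-increasing. The function $\phi$ is Lipschitz, and bounded uniformly in $\epsilon$. Writing $\varrho=|x-y|$, we have $\Delta\phi\geqslant(d-p)\,m(\varrho)/\varrho-C_r$. Here and below $C_r$ does not depend on $\epsilon$.

Apply It\^o's formula to $\pair\phi$, with $\phi$ mollified, and remove the mollification by Fatou's lemma. This gives
$$
2(d-p)\int_0^\tau\pair{m/\varrho}\,dt\leqslant C_r+2\int_0^\tau\pair{m\,|b(x)|}\,dt+M_\tau,
$$
where $M$ is a martingale with bounded quadratic variation and $M_0=0$. The right-hand side is finite a.s., because $m$ is bounded.

For $t<\tau$, each particle has at most $Cr^dN$ others within distance $r$. Let $\varrho_j$ be their distances from $X^i$. Both $1/\varrho$ and $m(\varrho)$ are non-increasing, so Chebyshev's sum inequality gives
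$$
\Bigl(\frac1N\sum_j\frac1{\varrho_j}\Bigr)\Bigl(\frac1N\sum_jm(\varrho_j)\Bigr)\leqslant Cr^d\,\frac1N\sum_j\frac{m(\varrho_j)}{\varrho_j}.
$$
The other particles contribute at most $A/r$ to $|b^i|$, and $(A/r)\,m\leqslant\frac{d-p}4\,m/\varrho+C_r$. So, if $CAr^d\leqslant(d-p)/4$, the drift term can be absorbed by the left-hand side. Taking expectations, we get $\mathbb E\int_0^\tau\pair{m/\varrho}dt\leqslant C_r$. Now let $\epsilon\downarrow0$.
\end{proof}

Thus the proof of Theorem \ref{thm1}(\textit{ii}) applies to every solution, and the exceptional event has probability at most $CN^Ce^{-cNr^d}$. Take $r=N^{-(1-\eta)/d}$, so that $Nr^d=N^\eta$. If $p$ is close enough to $2$, then $r^\theta\log\frac1r\lesssim N^{-1/d+\eta}$. Theorem \ref{thm2} follows from \eqref{w1} and \eqref{local}. \qed

\section{Proof of Theorem \ref{thm3}}

Since $K\in L^1$, the functions $\rho_s$ and $\varphi_s$ are smooth on $[0,T]\times\mathbb T^2$. Put
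$$
\Psi_s(x,y):=\tfrac12K(x-y)\cdot\bigl(\nabla\varphi_s(x)-\nabla\varphi_s(y)\bigr),\qquad\Psi_s(x,x):=0.
$$
Because $K$ is odd, It\^o's formula and the equation for $\varphi_s$ give
\begin{equation}\label{clt}
\langle\varphi_\zeta,\nu_\zeta\rangle=\langle\varphi_0,\nu_0\rangle+\frac{\sqrt2}N\sum_i\int_0^\zeta\nabla\varphi_s(X^i_s)\cdot dW^i_s+\int_0^\zeta\langle\Psi_s,\nu_s\otimes\nu_s\rangle\,ds.
\end{equation}

We show that the last term is $o(N^{-1/2})$ in probability. Take $r$ and $p$ as in the proof of Theorem \ref{thm2}, with $\eta=1/20$, and work outside the exceptional event. Let $R=N^{-1/3}\geqslant r$ and $\Psi^R=(P_{R^2}\otimes P_{R^2})\Psi_s$.

We have $|\nabla^j\Psi_s|\lesssim|x-y|^{-j}$ for $j\leqslant2$. Hence
$$
|\Psi_s-\Psi^R|\lesssim\frac{R^2}{R^2+|x-y|^2}.
$$
The right-hand side is slowly varying in $y$. So by \eqref{dens},
$$
|\langle\Psi_s-\Psi^R,\nu_s\otimes\nu_s\rangle|\lesssim R^2\log\tfrac1R.
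$$
The functions $\Psi_s(x,\cdot)$ are bounded in $W^{1,1}$. Therefore \eqref{test} and \eqref{local} give
$$
|\langle\Psi^R,\nu_s\otimes\nu_s\rangle|\leqslant\|P_{R^2}\nu_s\|_\infty\sup_x\bigl|\langle P_{R^2-r^2}\Psi_s(x,\cdot),P_{r^2}\nu_s\rangle\bigr|\lesssim N^{-\frac16+\eta}N^{-\frac12+\eta}.
$$
Both bounds are $o(N^{-1/2})$.

Multiply \eqref{clt} by $\sqrt N$. The first term on the right obeys the classical central limit theorem. The second is the terminal value of a continuous martingale starting from $0$. Its quadratic variation is bounded, and by Theorem \ref{thm2} it converges in probability to the constant $2\int_0^T\langle|\nabla\varphi_s|^2,\rho_s\rangle ds$. The exponential martingale identity, conditioned on $X_0$, shows that the two terms converge jointly to independent Gaussian variables. Since $\mathbb P(\zeta=T)\to1$, the theorem follows. \qed

\appendix

\section{}

We collect the pointwise estimates used above. The heat kernel of $\T$ is a sum of translated Gaussians. Therefore
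\begin{equation}\tag{A.1}\label{A1}
|\nabla\gamma_a|\lesssim a^{-1/2}\gamma_{2a},\qquad\gamma_a\leqslant(a'/a)^{d/2}\gamma_{a'}\quad(a\leqslant a').
\end{equation}

\medskip

\textbf{1.} For $0<a\leqslant2$,
\begin{equation}\tag{A.2}\label{A2}
P_a\omega\lesssim\min\{\omega,\,a^{-p/2}\}.
\end{equation}

\begin{proof}
Let $F=1+k^q+k(-\,\cdot)^q$. Split $F$ into its restrictions to $B(y,2\varrho)$ and to the complement. Apply Kolmogorov's inequality, with exponent $p/q<1$, to the maximal function of the first part. On $B(y,\varrho)$, the maximal function of the second part involves only balls of radius at least $\varrho$. This gives
$$
\avg_{B(y,\varrho)}\omega\lesssim\Bigl(\sup_{R\geqslant\varrho}\avg_{B(y,R)}F\Bigr)^{p/q}.
$$
Summing over $\varrho=2^j\sqrt a$, $j\geqslant0$, with Gaussian weights, we get
\begin{equation}\tag{$\star$}\label{star}
P_a\omega(y)\lesssim\Bigl(\sup_{R\geqslant\sqrt a}\avg_{B(y,R)}F\Bigr)^{p/q}.
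\end{equation}
The right-hand side is at most $\omega(y)$. It is also $\lesssim a^{-p/2}$, because $k\in\mathbf M_q$.
\end{proof}

\textbf{2.} We have
\begin{equation}\tag{A.3}\label{A3}
r^p\leqslant g\lesssim1,\qquad\lim_{r\downarrow0}\varepsilon_r=0,\qquad\text{and }\varepsilon_r\lesssim r\text{ if }k=A|x|^{-1},\ q<2.
\end{equation}

\begin{proof}
The first assertion follows from $\omega\geqslant1$ and \eqref{A2}.

Fix $z$ and a small $R_0>0$. For $y\in B(z,R_0)$, the balls in \eqref{star} of radius larger than $R_0$ contribute $O((r/R_0)^p)$ to $a^{p/2}P_a\omega(y)$. The points $y\notin B(z,R_0)$ contribute $O(e^{-R_0/r})$ to $g(z)$. Letting $r\downarrow0$ and then $R_0\downarrow0$, we obtain
$$
\limsup_{r\downarrow0}g(z)\lesssim\delta_k(z)^p+\delta_k(-z)^p=0\quad\text{a.e.}
$$
So $\varepsilon_r\to0$ by dominated convergence.

If $k=A|x|^{-1}$, then \eqref{star} gives $P_a\omega(y)\lesssim(|y|+\sqrt a)^{-p}$. Hence $g(z)\lesssim r^p(r+|z|)^{-p}$, and $\|g\|_1\lesssim r^p$ because $p<d$.
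\end{proof}

\textbf{3.} Let $D:=\int_0^{r^2}a^{-1/2}P_{2a}\omega\,da$. For $0<\vartheta<1$,
\begin{equation}\tag{A.4}\label{A4}
D\lesssim g^{1/p}\omega^{1/p'},\qquad r^{-1}D\lesssim\vartheta\omega+C_\vartheta P_{2r^2}\omega.
\end{equation}
If $|h|\leqslant\omega$ and $w=\int_0^{r^2}P_ah\,da$, then $|\nabla w|+|w|/r\lesssim D$.

\begin{proof}
We have $P_{2a}\omega\lesssim\min\{\omega,\,ga^{-p/2}\}$. For the first bound, split the integral at $a=(g/\omega)^{2/p}$ and use $p>1$. For the second, split it at $a=\vartheta^2r^2$ and use \eqref{A2} and \eqref{A1}. The last assertion follows from \eqref{A1}.
\end{proof}

\textbf{4.} If $|h|\leqslant\omega^{1/p}$ and $w=\int_0^{r^2}P_ah\,da$, then
\begin{equation}\tag{A.5}\label{A5}
|\nabla w|+|w|/r\lesssim r^\theta\omega^{1/p'}.
\end{equation}

\begin{proof}
By Jensen's inequality and \eqref{A2},
$$
P_{2a}|h|\lesssim\min\{\omega^{1/p},\,a^{-1/2}\}\leqslant\omega^{\theta/p}a^{-(1-\theta)/2}.
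$$
Multiply by $a^{-1/2}$, integrate over $(0,r^2)$, and note that $\theta/p=1/p'$.
\end{proof}

\end{document}
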